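\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Monotone transport between Poisson processes]{Stationary $c$-cyclically monotone transport between Poisson processes in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $d\geq 2$ independent Poisson processes in the plane admit a stationary transport plan that is cyclically monotone for the barycentric cost of exponent $p$ if and only if $p<1$. The critical case $p=1$, $d=2$ answers a question of Holroyd: no translation-invariant matching of two planar Poisson processes locally minimizes length. As a consequence, in the shortest matching of two large uniform samples from a square, almost all edges are much longer than the distance between neighbouring points. The proof uses the splitting functions of a cyclically monotone set.
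\end{abstract}

\maketitle

\section{Introduction and results}

Let $P_1,\dots,P_d$, $d\ge 2$, be independent Poisson processes of intensity one in $\RR^2$, each viewed both as a set and as a counting measure. A \emph{transport plan} is a measure $\mu$ on $E=(\RR^2)^d$ with marginals $P_1,\dots,P_d$. It is carried by its set of atoms $\Gamma\subseteq P_1\times\dots\times P_d$, and it is a \emph{matching} if every atom has mass one. A random plan is \emph{stationary} if its law is invariant under simultaneous translation of all $d$ coordinates. It may depend on randomness other than the points. For $p>0$ we consider the cost
\[
c_p(x_1,\dots,x_d)=\min_{b\in\RR^2}\sum_{i=1}^d|x_i-b|^p ,
\]
and we call a minimizing $b$ a barycenter of $x$. For $p=2$ this is the cost of \cite{GS98,AC11}. For $d=2$ it is a constant multiple of $|x_1-x_2|^p$.

Between probability measures, and for continuous costs with an integrable bound, $c$-cyclical monotonicity is a sufficient criterion for optimality with any number of marginals \cite{Gr18}. In our situation all plans have infinite total cost, so the criterion becomes the definition of optimality.

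\begin{definition}
A plan is \emph{$c$-cyclically monotone} if for all $x^{1},\dots,x^{n}\in\Gamma$, not necessarily distinct, and all permutations $\sigma_2,\dots,\sigma_d$ of $\{1,\dots,n\}$,
\[
\sum_{k=1}^n c\bigl(x^k\bigr)\le\sum_{k=1}^n c\bigl(x_1^{k},x_2^{\sigma_2(k)},\dots,x_d^{\sigma_d(k)}\bigr).
\]
\end{definition}

For $d=2$ it is enough to test distinct points. The $c_1$-cyclically monotone matchings are then the \emph{minimal} matchings of Holroyd \cite{Ho11}: no finite set of edges can be rematched with smaller total length.

Does a stationary $c_p$-cyclically monotone plan exist?

For two marginals the following is known. Holroyd \cite{Ho11} constructed stationary minimal matchings on the line and in dimension at least three, excluded them in a strip, and asked about the plane. There every stationary matching has infinite mean edge length \cite{HPPS09}. This does not decide the question, since the same is true on the line. Holroyd, Janson and W\"astlund \cite{HJW22} proved existence in the plane for $p<1$. Huesmann, Mattesini and Otto proved non-existence for $p=2$ in \cite{HMO23} and for $p>1$ in \cite{HMO24}, by a harmonic approximation that needs strict convexity of the cost. To our knowledge Holroyd's original case $p=1$ has remained open, and more than two marginals have not been treated. We settle all cases.

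\begin{theorem}\label{main}
Let $d\ge2$ and $p>0$. A stationary $c_p$-cyclically monotone transport plan between $P_1,\dots,P_d$ exists if and only if $p<1$. In particular, two independent Poisson processes in the plane have no stationary minimal matching.
\end{theorem}

At the critical exponent the answer depends on the shape of the unit ball.

\begin{theorem}\label{norm}
Let $d=2$ and $c(x_1,x_2)=\|x_1-x_2\|$ for a norm on $\RR^2$. If the norm is strictly convex, there is no stationary $c$-cyclically monotone plan. Otherwise there is a stationary $c$-cyclically monotone matching.
\end{theorem}

There is also a consequence for the finite problem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT84}. They showed that the shortest matching of two uniform $N$-samples from a square of area $N$ has mean edge length of order $\sqrt{\log N}$. A small proportion of long edges could account for this, and there are indeed matchings whose typical edge stays bounded (see the proof of Lemma \ref{exist}). The shortest matching is not one of them.

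\begin{theorem}\label{finite}
Match $N$ red to $N$ blue independent uniform points of a square of area $N$ so that the total Euclidean length is minimal. For every $L<\infty$, the expected proportion of edges of length at most $L$ tends to $0$ as $N\to\infty$.
\end{theorem}

The edges of a minimal matching do not cross, and Holroyd's question arose from the problem, attributed in \cite{Ho11} to Peres, of finding a stationary matching without crossings. Theorem \ref{main} rules out this route to it, but we do not decide that problem. For $d\geq3$ our proof needs the repetitions allowed in Definition 1.1, which is the definition of \cite{Gr18}.

\section{Proof of Theorem \ref{main}}

The outline of the non-existence proof is that of \cite{HMO23}. Every plan has length of order at least $R^2\sqrt{\log R}$ in a disc of radius $R$, and we show that a stationary monotone plan would have length $o(R^2\sqrt{\log R})$. We obtain the upper bound in a different way, on the dual side. Splitting functions express the local cost as a pairing with the fluctuations of the Poisson processes. These fluctuations are spread over $\log R$ scales, and stationarity prevents the splitting functions from following all of them. As in \cite{AST19}, the fluctuations are measured by the electric field of the points.

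We use the following result in the form given in \cite[Lemma 2.5 of the arXiv version]{Gr18}.

\begin{lemma}\label{split}
Let $c:E\to[0,\infty)$ be continuous and let $\Gamma\subseteq E$ be $c$-cyclically monotone. Then there are functions $\varphi_i:\RR^2\to[-\infty,\infty)$ with $\sum_i\varphi_i(x_i)\le c(x)$ on $E$ and with equality on $\Gamma$.
\end{lemma}

If $\Gamma$ is the set of atoms of a plan, $\varphi_i$ is finite on $P_i$.

\medskip
\noindent\textbf{Notation.}
Let $D(x)=\max_{i,j}|x_i-x_j|$. Then $c_p$ is comparable to $D^p$, and barycenters lie in the convex hull of the $x_i$. Let $\xi_i=P_i-dy$, and write $\langle g,\nu\rangle=\int g\,d\nu$. We use the discs $B_R=B_R(0)$ and the averaged norms
\[
\|F\|_{q,R}=\Bigl(\frac1{|B_R|}\int_{B_R}|F|^q\,dy\Bigr)^{1/q}.
\]
The radius $R\ge2$ is an integer, and $o(1)$ is a random quantity that tends to $0$ almost surely as $R\to\infty$. Constants $C$ are deterministic and independent of $R$. The cutoff $\chi=\chi_R$ takes values in $[0,1]$, is $1/R$-Lipschitz, equals $1$ on $B_R$ and vanishes outside $B_{2R}$. Finally, $\theta$ is a smooth radial probability density supported in $B_1$, and $\theta_R=R^{-2}\theta(\cdot/R)$.

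The law of $(P_1,\dots,P_d)$ is ergodic. Hence almost every ergodic component of a stationary joint law has this same Poisson marginal, and we may always pass to such a component. By the ergodic theorem, the averages over $B_R$ of an integrable stationary ergodic field $F$ converge almost surely. If $F$ is bounded, then $F(R\,\cdot)\to\EE F(0)$ weakly$^*$, almost surely. Two consequences will be used:
\begin{align}
\dist(y,S)&=o(|y|)&&\text{if $S$ is a non-empty stationary ergodic point process,}\label{holes}\\
u(y)&=e\cdot y+o(|y|)&&\text{if $\nabla u$ is bounded, stationary and ergodic with mean $e$.}\label{shape}
\end{align}
For \eqref{holes} take $F=\one_{\{\dist(\cdot,S)\le1\}}$. For \eqref{shape} apply the Arzel\`a--Ascoli theorem to $u(R\,\cdot)/R$.

Put $\Theta(r)=\int_{B_r}\theta$ and
\[
K_R(y)=\bigl(\Theta(|y|)-\Theta(|y|/R)\bigr)\frac{y}{2\pi|y|^2}.
\]
This is a smooth, odd gradient field supported in $\overline{B_R}$, and
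\begin{equation}\label{kernel}
\dv K_R=\theta-\theta_R,\qquad |\nabla^kK_R(y)|\le\frac{C_k}{(1+|y|)^{1+k}},\qquad \int|K_R|^2=\frac{\log R}{2\pi}+O(1).
\end{equation}
The $k$-th cumulant of $\langle f,\xi_i\rangle$ is $\int f^k$ for $k\ge2$. Hence
\begin{equation}\label{moments}
\EE|\langle f,\xi_i\rangle|^s\le C_s\bigl(\|f\|_{L^2}+\|f\|_{L^\infty}\bigr)^s\qquad(1\le s<\infty).
\end{equation}

\begin{lemma}\label{noise}
Let $1<q<\infty$. There are random variables $N_R\ge1$, with every moment bounded uniformly in $R$, such that for all $i$ and all Lipschitz functions $g$ vanishing outside $B_{2R}$,
\[
|\langle g,\xi_i\rangle|\le N_R\,R^2\sqrt{\log R}\;\|\nabla^*g\|_{q,3R},\qquad\text{where }\ \nabla^*g(y)=\operatorname*{ess\,sup}_{B_2(y)}|\nabla g|.
\]
\end{lemma}

\begin{proof}
Write $g=(g-g*\theta)+g*\dv K_R+g*\theta_R$. Since $|g-g*\theta|\le\nabla^*g(y)$ on $B_1(y)$, we get
\[
|\langle g,\xi_i\rangle|\le C\int\nabla^*g(y)\bigl(1+P_i(B_1(y))\bigr)dy+\int|\nabla g|\,|K_R*\xi_i|+\int|g|\,|\theta_R*\xi_i| .
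\]
All three integrands vanish outside $B_{3R}$, and $\|g\|_{q,3R}\le CR\|\nabla g\|_{q,3R}$. By H\"older's inequality we can take $N_R=1+C\sum_i\|H_i\|_{q',3R}$, where $q'=q/(q-1)$ and
\[
H_i(y)=1+P_i(B_1(y))+\frac{|K_R*\xi_i(y)|}{\sqrt{\log R}}+R\,|\theta_R*\xi_i(y)| .
\]
The field $H_i$ is stationary. Its moments are bounded uniformly in $R$ by \eqref{kernel} and \eqref{moments}.
\end{proof}

For $p\ge1$ and a plan $\mu$, we measure the local cost by
\[
M(R)=\frac1{R^2}\int_{\{|x_1|\le R\}}D(x)^p\,d\mu(x).
\]
The next lemma contains a local form of the lower bound of \cite{AKT84}; compare \cite{HMO23}.

\begin{lemma}\label{criterion}
Let $p\ge1$, and let $N_R$ be as in Lemma \ref{noise}. No random plan satisfies both of the following almost surely:
\begin{enumerate}[(a)]
\item $\sup_{x\in\Gamma}\bigl(D(x)-\varepsilon|x_1|\bigr)<\infty$ for every $\varepsilon>0$;
\item $M(R)\le o(1)\bigl(M(10R)+N_R^p(\log R)^{p/2}\bigr)$.
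\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that both hold. By (a) we have $M(R)=O(R^p)$, and for large $R$
\begin{equation}\label{local}
\text{if the convex hull of $x\in\Gamma$ meets $B_R$, then all $x_i$ lie in $B_{2R}$.}
\end{equation}
Let $\varepsilon(R)$ be the quotient of $M(R)$ by the bracket in (b), and put $\bar\varepsilon(R)=\sup_{r\ge R}\varepsilon(r)$. As soon as $\bar\varepsilon(R)\le10^{-p-1}$, iterating (b) gives
\[
M(R)\le\bar\varepsilon(R)\sum_{k\ge0}10^{-(p+1)k}N_{10^kR}^p\bigl(\log(10^kR)\bigr)^{p/2},
\]
because $10^{-(p+1)k}M(10^kR)\to0$. The series has expectation at most $C(\log R)^{p/2}$. Thus $M(R)/(\log R)^{p/2}\to0$ in probability, and by H\"older's inequality
\begin{equation}\label{short}
\frac1{R^2\sqrt{\log R}}\int_{\{|x_1|\le4R\}}D\,d\mu\to0\quad\text{in probability.}
\end{equation}

Now consider the stationary field $F=K_R*(P_1-P_2)$. By \eqref{kernel} and \eqref{moments}, $\EE|F(y)|^2=\frac1\pi\log R+O(1)$ and $\EE|F(y)|^4\le C(\log R)^2$. The Paley--Zygmund inequality gives $a>0$ such that, for all $y$ and all large $R$,
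\begin{equation}\label{PZ}
\PP\bigl(|F(y)|^2>\tfrac1{10}\log R\bigr)\ge a .
\end{equation}
On the other hand, $F(y)=\int\bigl(K_R(y-x_1)-K_R(y-x_2)\bigr)d\mu(x)$. Hence $F=-\nabla K_R*j$ on $B_R$, where $j$ is the vector measure
\[
j=\int_{\{[x_1,x_2]\cap B_{2R}\neq\emptyset\}}(x_1-x_2)\int_0^1\delta_{x_2+t(x_1-x_2)}\,dt\;d\mu(x).
\]
By \eqref{local}, its total variation is at most $\int_{\{|x_1|\le4R\}}D\,d\mu$ for large $R$.

The entries of $\nabla K_R$ have Fourier transforms $k_\alpha k_\beta|k|^{-2}\bigl(\hat\theta(k)-\hat\theta(Rk)\bigr)$, which are bounded by $2$. Their gradients are bounded by $C|y|^{-3}$. By the Calder\'on--Zygmund theorem \cite[Ch.~II, \S2]{St70}, convolution with $\nabla K_R$ is therefore of weak type $(1,1)$, with a constant independent of $R$. The bound extends to finite measures by mollification. Thus, for large $R$,
\[
\frac{\bigl|\{y\in B_R:|F(y)|^2>\frac1{10}\log R\}\bigr|}{|B_R|}\le\frac{C}{R^2\sqrt{\log R}}\int_{\{|x_1|\le4R\}}D\,d\mu .
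\]
The left side is at most $1$ and tends to $0$ in probability by \eqref{short}. But its expectation is at least $a$ by \eqref{PZ}.
\end{proof}

We turn to the critical exponent. Until the end of Lemma \ref{one}, $\|\cdot\|$ is a norm on $\RR^2$ with dual norm $\|\cdot\|_*$, and $c(x)=\min_b\sum_i\|x_i-b\|$.

\begin{definition}
A \emph{calibration} of a measure $\mu$ on $E$ is a tuple $u=(u_1,\dots,u_d)$ of functions on $\RR^2$, each $1$-Lipschitz for $\|\cdot\|$, such that
\[
\sum_iu_i(y)\le0\quad\text{for all }y\in\RR^2,\qquad\sum_iu_i(x_i)=c(x)\quad\text{for all }x\in\operatorname{supp}\mu .
\]
We identify calibrations that differ by constants with sum zero.
\end{definition}

For a barycenter $b$ of $x$ we have $\sum_iu_i(x_i)\le\sum_iu_i(b)+\sum_i\|x_i-b\|\le c(x)$. On the support of $\mu$ equality holds throughout, so there
\begin{equation}\label{tight}
u_i(x_i)-u_i(b)=\|x_i-b\|\qquad\text{for every $i$ and every barycenter $b$.}
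\end{equation}

\begin{lemma}\label{calib}
If there is a stationary $c$-cyclically monotone plan, then there is a stationary ergodic pair $(\mu,u)$ consisting of a plan and a calibration of it.
\end{lemma}

\begin{proof}
For a fixed realization take $\varphi_i$ from Lemma \ref{split} and set
\[
u_i(y)=\sup_{z\in P_i}\bigl(\varphi_i(z)-\|z-y\|\bigr).
\]
Then $u_i>-\infty$ and $\sum_iu_i\le0$, so each $u_i$ is finite and $1$-Lipschitz. As $u_i\ge\varphi_i$ on $P_i$, we have $\sum_iu_i(x_i)\ge c(x)$ on $\Gamma$. The opposite inequality was noted above, so $u$ is a calibration.

Normalize calibrations by $u_2(0)=\dots=u_d(0)=0$. Then
\begin{equation}\label{normal}
|u_1(0)|\le\sum_i\|x_i\|\qquad\text{for every }x\in\operatorname{supp}\mu .
\end{equation}
Give measures the vague topology and functions the topology of locally uniform convergence. The set of pairs $(\mu,u)$ with $u$ a calibration of $\mu$ is closed, because each point in the support of a vague limit is a limit of points in the supports. Translation followed by normalization acts continuously on this set.

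Choose $u$ as a measurable function of $\mu$, and average the law of $(\mu,u)$ over the translations in $B_n$. The law of $\mu$ does not change, so by \eqref{normal} the averages are tight. Any limit point as $n\to\infty$ is stationary and is carried by the same closed set. Take an ergodic component.
\end{proof}

\begin{lemma}\label{slope}
Let $(\mu,u)$ be as in Lemma \ref{calib}, and let $e_i=\EE\nabla u_i$. Then $\|e_i\|_*=1$ for some $i$.
\end{lemma}

\begin{proof}
Clearly $\|e_i\|_*\le1$. Suppose that $\delta=1-\max_i\|e_i\|_*$ is positive. We verify (a) and (b) of Lemma \ref{criterion} for $p=1$.

By \eqref{shape}, the functions $\psi_i(y)=u_i(y)-e_i\cdot y$ are $o(|y|)$. Since $\sum_iu_i\le0$, it follows that $\sum_ie_i=0$ and $\sum_i\psi_i\le0$. For $x\in\Gamma$ with barycenter $b$,
\begin{equation}\label{coercive}
\sum_i\psi_i(x_i)=c(x)-\sum_ie_i\cdot(x_i-b)\ge\delta\,c(x)\ge D(x)/C .
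\end{equation}
For every $\varepsilon>0$ the left side is at most $\varepsilon(|x_1|+D(x))$ plus a random constant. This proves (a), and hence \eqref{local}.

Multiply \eqref{coercive} by $\chi(x_1)$ and integrate. As $\mu$ has marginals $P_i=\xi_i+dy$,
\[
\frac{R^2M(R)}C\le\sum_i\langle\chi\psi_i,\xi_i\rangle+\int\chi\sum_i\psi_i\,dy+\sum_i\int\bigl(\chi(x_1)-\chi(x_i)\bigr)\psi_i(x_i)\,d\mu .
\]
The middle term is not positive. In the last term, only tuples inside $B_{4R}$ contribute when $R$ is large. For them $|\chi(x_1)-\chi(x_i)|\le D(x)/R$ and $|\psi_i(x_i)|\le o(1)R$. So the last term is at most $o(1)R^2M(10R)$.

For the first term fix an integer $T$ and let $\psi=\psi_i*\theta_T$. Then $|\psi_i-\psi|\le CT$, so
\[
|\langle\chi(\psi_i-\psi),\xi_i\rangle|\le CTR^2\qquad\text{for large }R .
\]
Moreover $|\nabla^2\psi|\le C/T$ and $\psi(y)=o(|y|)$. Hence $\nabla^*(\chi\psi)\le|\nabla\psi|+C/T+o(1)$ uniformly on $B_{3R}$, and the ergodic theorem gives
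\[
\limsup_{R\to\infty}\|\nabla^*(\chi\psi)\|_{2,3R}\le\kappa(T):=\bigl(\EE|\nabla\psi(0)|^2\bigr)^{1/2}+C/T .
\]
By Lemma \ref{noise} with $q=2$,
\[
\limsup_{R\to\infty}\frac{|\langle\chi\psi_i,\xi_i\rangle|}{N_RR^2\sqrt{\log R}}\le\kappa(T)\qquad\text{almost surely.}
\]
Now $\nabla\psi(0)=\int\theta_T\nabla\psi_i$ is bounded and tends to $0$ almost surely as $T\to\infty$. Therefore $\kappa(T)\to0$, and the upper limit is $0$. This proves (b), in contradiction to Lemma \ref{criterion}.
\end{proof}

\begin{lemma}\label{one}
There is no stationary ergodic pair $(\mu,u)$ of a plan and a calibration if $d=2$ and the norm is strictly convex, or if $d\ge3$ and the norm is Euclidean.
\end{lemma}

\begin{proof}
By Lemma \ref{slope} we may assume $\|e_1\|_*=1$. Choose a deterministic $v$ with $\|v\|=e_1\cdot v=1$. The field $\partial_vu_1$ is at most $1$ and has mean $1$. Hence $u_1(y+v)=u_1(y)+1$ for all $y$, almost surely. For $x\in\Gamma$ with barycenter $b$, \eqref{tight} gives
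\[
\|x_1-b\|+\|v\|=u_1(x_1+v)-u_1(b)\le\|x_1-b+v\| .
\]
By strict convexity, $x_1-b\in[0,\infty)v$.

If $d=2$ we may take $b=x_2$. But almost surely no pair in $P_1\times P_2$ has its difference parallel to $v$.

Let $d\ge3$. A non-collinear tuple has a unique Euclidean barycenter $b(x)$. For unit vectors $w$, let $A_w$ be the set of non-collinear $x$ with $x_1-b(x)\in(0,\infty)w$. These sets are disjoint and are rotated copies of each other, so they are Lebesgue null. Almost surely, no element of $P_1\times\dots\times P_d$ is collinear or lies in $A_v$. Thus $b(x)=x_1$ on $\Gamma$, and \eqref{tight} gives $u_2(x_2)-u_2(x_1)=|x_2-x_1|$. So $(-u_2,u_2)$ calibrates the projection of $\mu$ to the first two coordinates, which the case $d=2$ excludes.
\end{proof}

For $p>1$ the splitting functions need not be Lipschitz, and no moment of $D$ is known to be finite. Here we work with each realization separately, so the $\varphi_i$ need not be chosen measurably.

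\begin{lemma}\label{growth}
For $p>1$, a stationary ergodic $c_p$-cyclically monotone plan satisfies (a).
\end{lemma}

\begin{proof}
Choose $L$ so large that the processes $S_i=\{y_i:y\in\Gamma,\ D(y)\le L\}$ are non-empty, and choose $\delta\in(0,1)$ with $(2\delta)^p<\delta/2$. Let $x\in\Gamma$ have barycenter $b$, and pick $i$ with $r=|x_i-b|\ge D(x)/2$. Put $w=x_i+\delta(b-x_i)$.

Suppose that $r\ge2L/\delta$ and that some $y\in\Gamma$ has $D(y)\le L$ and $|y_i-w|\le\delta r/2$. Exchange $x_i$ and $y_i$, and estimate the new costs using the old barycenters. The cost of $x$ falls by at least $r^p-(1-\delta/2)^pr^p\ge\delta r^p/2$. The cost of $y$ rises by at most $(3\delta r/2+L)^p\le(2\delta r)^p$. This contradicts monotonicity.

Hence $r<2L/\delta$ or $\delta r/2\le\dist(w,S_i)$. Since $|w|\le|x_1|+D(x)$, (a) follows from \eqref{holes}.
\end{proof}

\begin{lemma}\label{super}
For $p>1$, a stationary ergodic $c_p$-cyclically monotone plan satisfies (b), with $N_R$ from Lemma \ref{noise} for a suitable $q$.
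\end{lemma}

\begin{proof}
Let $p'=p/(p-1)$. Fix $1<q<p'<r<\infty$ with $1/q-1/r<1/2$. Consider the stationary fields
\begin{gather*}
\rho(y)=\max_i\dist(y,P_i),\qquad n(y)=1+\sum_iP_i(B_1(y)),\\
Q(y)=1+\sum_i\int D(x)^pe^{-|y-x_i|}\,d\mu(x),\qquad G=e^{\rho}\,Q^{1/p'} .
\end{gather*}
The fields $n$ and $e^\rho$ have all moments, as do their suprema over a unit square. So their averaged norms stay bounded as $R\to\infty$, and $\sup_{B_R}ne^\rho=o(R)$ by the Borel--Cantelli lemma. By Lemma \ref{growth}, $Q$ is finite. Also $G(y')\le e^{2|y-y'|}G(y)$.

Put $\Lambda=\|Q\|_{1,5R}+(\log R)^{p/2}$. For large $R$, a tuple with $|x_1|>10R$ has $D(x)\le|x_1|/4$, so all its coordinates are at distance at least $|x_1|/4$ from $B_{5R}$. Such tuples contribute $o(1)$ to $\Lambda$. Therefore, for large $R$,
\begin{equation}\label{Lambda}
\Lambda\le C\bigl(M(10R)+(\log R)^{p/2}\bigr).
\end{equation}
With $1/s=1/q-1/p'$, H\"older's inequality gives for every $t>0$
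\[
\|G\|_{q,5R}\le t^{1/p'}\|e^\rho\|_{q,5R}+\|e^\rho\one_{\{Q>t\}}\|_{s,5R}\,\Lambda^{1/p'} .
\]
The factor in front of $\Lambda^{1/p'}$ converges to $\bigl(\EE[e^{s\rho(0)}\one_{\{Q(0)>t\}}]\bigr)^{1/s}$, which is small for large $t$. As $\Lambda\to\infty$, we obtain
\begin{equation}\label{Gsmall}
\|G\|_{q,5R}\le o(1)\,\Lambda^{1/p'} .
\end{equation}

Take $\varphi_i$ from Lemma \ref{split}. If $x\in\Gamma$ has barycenter $b$ and $x_i=z$, then for every $z'\in P_i$,
\begin{equation}\label{incr}
\varphi_i(z')-\varphi_i(z)\le|z'-b|^p-|z-b|^p\le p\,|z-z'|\bigl(D(x)+|z-z'|\bigr)^{p-1}.
\end{equation}
The set $\{x_i=z\}$ has $\mu$-mass one, and for every $y$
\begin{equation}\label{atom}
\int_{\{x_i=z\}}D^p\,d\mu\le e^{|y-z|}Q(y).
\end{equation}
So in \eqref{incr} we can choose $x$ with $D(x)^p\le e^{|y-z|}Q(y)$. It follows that
\[
|\varphi_i(z)-\varphi_i(z')|\le CG(y)\qquad\text{for all $z,z'\in P_i$ within distance $\rho(y)+2$ of $y$.}
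\]
Let $z_i(y)$ be a point of $P_i$ nearest to $y$, and put $\Phi_i=(\varphi_i\circ z_i)*\theta$. For $|y'-y|\le1$ the point $z_i(y')$ is within distance $\rho(y)+2$ of $y$, and $\sum_i\varphi_i(z_i(y'))\le d\,\rho(y')^p$. Consequently
\begin{equation}\label{Phi}
|\nabla\Phi_i|\le CG,\qquad\sum_i\Phi_i\le CG,\qquad|\varphi_i(z)-\Phi_i(y)|\le CG(y)\ \ \text{for }z\in P_i\cap B_1(y).
\end{equation}
Let $m_i=\int\chi\Phi_i\big/\int\chi$. By the Sobolev--Poincar\'e inequality,
\begin{equation}\label{SP}
\|\Phi_i-m_i\|_{r,5R}\le CR\,\|G\|_{q,5R}.
\end{equation}

Multiply the identity $c_p(x)=\sum_i\varphi_i(x_i)$ by $\chi(x_1)$ and integrate against $\mu$. Since $\int\chi(\Phi_i-m_i)\,dy=0$, we get
\begin{align*}
\frac{R^2M(R)}{C}\le{}&\langle\chi,P_1\rangle\sum_im_i+\sum_i\langle\chi(\varphi_i-\Phi_i),P_i\rangle+\sum_i\langle\chi(\Phi_i-m_i),\xi_i\rangle\\
&+\sum_i\int\bigl(\chi(x_1)-\chi(x_i)\bigr)\bigl(\varphi_i(x_i)-m_i\bigr)\,d\mu .
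\end{align*}
We bound the four terms from above, for large $R$.

By \eqref{Phi} and \eqref{Gsmall}, the first two terms are at most
\[
C\int_{B_{3R}}nG\le CR^2\|G\|_{q,5R}\le o(1)R^2\Lambda .
\]

For the third, $\nabla^*(\chi(\Phi_i-m_i))\le CG+|\Phi_i-m_i|/R$. By Lemma \ref{noise}, \eqref{SP}, \eqref{Gsmall} and Young's inequality, this term is at most
\[
o(1)\,R^2N_R\sqrt{\log R}\;\Lambda^{1/p'}\le o(1)R^2\bigl(N_R^p(\log R)^{p/2}+\Lambda\bigr).
\]

In the fourth term, only tuples inside $B_{4R}$ contribute, and $|\chi(x_1)-\chi(x_i)|\le D(x)/R$. Group the tuples by $z=x_i$. For $y\in B_1(z)$, \eqref{atom} gives $\int_{\{x_i=z\}}D\,d\mu\le CQ(y)^{1/p}$. Using \eqref{Phi}, averaging over $y\in B_1(z)$ and summing over $z$, we bound the $i$-th summand by
\[
\frac CR\int_{B_{5R}}n\,Q^{1/p}|\Phi_i-m_i|\,dy+\frac CR\int_{B_{5R}}n\,e^\rho Q\,dy .
\]
As $1/p+1/r<1$, H\"older's inequality with \eqref{SP} and \eqref{Gsmall} bounds the first part by $CR^2\Lambda^{1/p}\|G\|_{q,5R}\le o(1)R^2\Lambda$. The second part is at most $o(1)R^2\Lambda$ because $\sup_{B_{5R}}ne^\rho=o(R)$.

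Together with \eqref{Lambda}, these bounds give (b).
\end{proof}

The remaining range is easier. For $d=2$ it is due to \cite{HJW22}.

\begin{lemma}\label{exist}
For $p<1$ there is a stationary $c_p$-cyclically monotone plan.
\end{lemma}

\begin{proof}
Let $N=4^m$, and take $d$ independent uniform $N$-samples from a square of area $N$. For $k=0,\dots,m$ in turn, form as many $d$-tuples of unused points as possible inside each dyadic square of side $2^k$. After step $k$, the number of unused points in such a square is at most $d$ times the largest difference of two sample counts, and so has mean at most $C2^k$. The expected number of tuples formed at step $k$ is thus at most $CN2^{-k}$. The resulting matching has expected cost at most $CN\sum_k2^{(p-1)k}\le CN$.

Let $\mu_N$ be an optimal transport plan between the samples. It obeys the same bound. It is $c_p$-cyclically monotone, since otherwise a small multiple of a cheaper rearrangement would improve it.

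Move the origin to an independent uniform point of the square. Along a subsequence, the samples and $\mu_N$ converge jointly in law, for the vague topologies, to a stationary limit $(P_1,\dots,P_d,\mu)$ with independent Poisson processes $P_i$. By Markov's inequality,
\[
\EE\,\mu_N(x_i\in B_R,\ D>t)\le CR^2t^{-p}.
\]
So no mass is lost, and $\mu$ has marginals $P_i$. Monotonicity passes to the support of the limit because $c_p$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $p<1$ is Lemma \ref{exist}. For $p=1$ combine Lemmas \ref{calib} and \ref{one}. For $p>1$, an ergodic component of a stationary monotone plan would satisfy (a) and (b) by Lemmas \ref{growth} and \ref{super}, contrary to Lemma \ref{criterion}.
\end{proof}

\section{Proofs of Theorems \ref{norm} and \ref{finite}}

\begin{proof}[Proof of Theorem \ref{norm}]
For a strictly convex norm, apply Lemmas \ref{calib} and \ref{one}.

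Otherwise the unit sphere contains a segment. Let $V$ be the cone over it. Then $V$ has non-empty interior, and there is $e\in\RR^2$ with $e\cdot v\le\|v\|$ for all $v$ and with equality on $V$. Call a pair $x$ admissible if $x_1-x_2\in V$. Any set of admissible pairs is split by the functions $e\cdot x_1$ and $-e\cdot x_2$, and so is $c$-cyclically monotone. It remains to find a stationary matching made of admissible pairs.

For $k=1,2,\dots$ take an independent, uniformly shifted grid of squares of side $k$. At step $k$, go through the admissible pairs in each square in order of length, and match a pair if both of its points are still free. This yields a stationary partial matching. Almost surely every pair lies in a common square at some step, so no admissible pair has both points unmatched at the end.

In an ergodic component, the mass transport principle shows that the sets $U_1,U_2$ of unmatched points have equal intensity. If it were positive, then by \eqref{holes} the cone $z-V$ would meet $U_2$ for every $z\in U_1$, a contradiction. So all points are matched.
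\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\mu_N$ be the shortest matching. By Kantorovich duality there is a $1$-Lipschitz function $u_N$ on $\RR^2$ with $u_N(x_1)-u_N(x_2)=|x_1-x_2|$ on all its edges. Move the origin to an independent uniform point of the square, and normalize $u_N(0)=0$.

Every subsequence has a further subsequence along which the two samples, $\mu_N$ and $u_N$ converge jointly in law. The limit $(P_1,P_2,\mu,u)$ is stationary, with $u$ taken modulo constants. Here $P_1,P_2$ are independent Poisson processes, $\mu$ is a partial matching, and $u(x_1)-u(x_2)=|x_1-x_2|$ on the edges of $\mu$.

By Skorokhod's representation we may assume that the convergence is almost sure. A point $z$ left unmatched by $\mu$ is then a limit of points whose partners tend to infinity. Since $u_N$ is affine with slope one along each edge, there is a unit vector $w$ with
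\begin{equation}\label{ray}
|u(z+tw)-u(z)|=t\qquad\text{for all }t\ge0 .
\end{equation}

Pass to an ergodic component and let $e=\EE\nabla u$. If $\mu$ matched all points, $(u,-u)$ would be a calibration of a plan, which Lemma \ref{one} excludes. So there are unmatched points, and \eqref{ray} and \eqref{shape} give $|e|=1$. As $|\nabla u|\le1$, this forces $\nabla u=e$ almost everywhere. Every edge of $\mu$ is then parallel to $e$, and therefore $\mu=0$ almost surely.

Consequently $Z_N=\mu_N(|x_1|\le1,\ |x_1-x_2|\le L)$ tends to $0$ in probability. It is bounded by the number of red points in the unit disc, which is uniformly integrable, so $\EE Z_N\to0$. For $N\geq4$, at least a quarter of the unit disc around any point of the square lies in the square. Hence the expected proportion of edges of length at most $L$ is at most $\frac4\pi\EE Z_N$.
\end{proof}

\begin{thebibliography}{HPPS09}

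\bibitem[AC11]{AC11} M. Agueh and G. Carlier. Barycenters in the Wasserstein space. \emph{SIAM J. Math. Anal.} 43 (2011), 904--924.

\bibitem[AKT84]{AKT84} M. Ajtai, J. Koml\'os and G. Tusn\'ady. On optimal matchings. \emph{Combinatorica} 4 (1984), 259--264.

\bibitem[AST19]{AST19} L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173 (2019), 433--477.

\bibitem[GS98]{GS98} W. Gangbo and A. \'Swi\c{e}ch. Optimal maps for the multidimensional Monge-Kantorovich problem. \emph{Comm. Pure Appl. Math.} 51 (1998), 23--45.

\bibitem[Gr18]{Gr18} C. Griessler. $C$-cyclical monotonicity as a sufficient criterion for optimality in the multimarginal Monge-Kantorovich problem. \emph{Proc. Amer. Math. Soc.} 146 (2018); arXiv:1601.05608.

\bibitem[Ho11]{Ho11} A. E. Holroyd. Geometric properties of Poisson matchings. \emph{Probab. Theory Related Fields} 150 (2011), 511--527.

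\bibitem[HJW22]{HJW22} A. E. Holroyd, S. Janson and J. W\"astlund. Minimal matchings of point processes. \emph{Probab. Theory Related Fields} 184 (2022), 571--611.

\bibitem[HPPS09]{HPPS09} A. E. Holroyd, R. Pemantle, Y. Peres and O. Schramm. Poisson matching. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009), 266--287.

\bibitem[HMO23]{HMO23} M. Huesmann, F. Mattesini and F. Otto. There is no stationary cyclically monotone Poisson matching in 2d. \emph{Probab. Theory Related Fields} 187 (2023), 629--656.

\bibitem[HMO24]{HMO24} M. Huesmann, F. Mattesini and F. Otto. There is no stationary $p$-cyclically monotone Poisson matching in 2D. \emph{Electron. J. Probab.} 29 (2024).

\bibitem[St70]{St70} E. M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\end{thebibliography}

\end{document}
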